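\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{Uniquely hamiltonian graphs with arbitrary\\ minimum degree and connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brinkmann and De Pauw decided, with three exceptions, which sets with minimum at most $4$ are degree sets of uniquely hamiltonian graphs. We extend this to every minimum. For each $d\ge 4$, all but finitely many of the finite sets that have minimum $d$ and contain an even number are degree sets of $3$-connected uniquely hamiltonian graphs. In particular, no constant minimum degree forces a second hamiltonian cycle. We obtain uniquely hamiltonian graphs with $n$ vertices and minimum degree $\Omega(\log n/\log\log n)$, close to the known upper bound $O(\log n)$.

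We also construct $k$-connected uniquely hamiltonian graphs for every $k$.
\end{abstract}

\section{Introduction}

Large degrees help a graph to have a hamiltonian cycle, and one may expect that they also prevent it from being \emph{uniquely hamiltonian}, that is, from having exactly one. For regular graphs this is true. Extending a theorem of Smith \cite{Tutte}, Thomason \cite{Thomason} showed that every uniquely hamiltonian graph has a vertex of even degree. Uniquely hamiltonian $d$-regular graphs were excluded for $d\ge300$ by Thomassen \cite{Thomassen}, for $d\ge23$ by Haxell, Seamone and Verstra\"ete \cite{HSV}, and recently for $d\ge17$ by Liu, Liu and Ning \cite{LLN}. Sheehan's conjecture \cite{Sheehan} would exclude them for all $d\ge3$.

Less is known without regularity. Bondy and Jackson \cite{BJ} proved that a uniquely hamiltonian graph on $n$ vertices has minimum degree $O(\log n)$, and the constant was improved in \cite{AJ}. Examples with minimum degree $3$ are due to Entringer and Swart \cite{ES}, and examples with minimum degree $4$ to Fleischner \cite{F}. The work closest to ours is by Brinkmann and De Pauw \cite{BDP}. They characterized the degree sets with minimum $2$ or $3$ and realized every set with minimum $4$ other than $\{4\}$, $\{4,5\}$ and $\{4,6\}$. To our knowledge no example with minimum degree $5$ was known, and it was open whether some constant minimum degree forces a second hamiltonian cycle (see \cite[Section 4]{GKN}).

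We will show that there is no such constant, and that for each minimum $d$ Thomason's condition is the only obstruction, apart from finitely many sets. The same construction gives uniquely hamiltonian graphs of arbitrarily large connectivity, which disproves Fleischner's conjecture \cite{F} that their connectivity is at most $3$. The three exceptional sets of \cite{BDP} remain undecided.

Graphs are finite and simple. Multigraphs may have parallel edges but no loops. An edge \emph{leaves} a vertex set if exactly one of its ends lies in the set. We will often use that a hamiltonian cycle has a positive even number of edges leaving any nonempty proper vertex set. The same holds for a hamiltonian path with both ends outside the set.

The following notions are taken from \cite{BDP}. The set of vertex degrees of $G$ is denoted by $M_{deg}(G)$. A finite set $M$ of integers with minimum $d\ge3$ is \emph{realized} by $G$ if $G$ is $3$-connected, uniquely hamiltonian and $M_{deg}(G)=M$. In that case $M$ is \emph{uhc-realizable}. A set $M$ with $|M|>1$ is \emph{strongly uhc-realizable} if for every partition of $M\setminus\{d\}$ into possibly empty sets $D_1,D_2$ there are constants $c_1,c_2>0$ and infinitely many graphs $G$ realizing $M$ in which each degree in $D_1$ occurs at most $c_1$ times and each degree in $D_2$ at least $c_2|V(G)|$ times.

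\section{Minimum degree 4}

We begin by showing that a single graph is enough to realize many sets strongly.

Let $G$ be uniquely hamiltonian and $x\in V(G)$. We call $G-x$ a \emph{piece}. Its \emph{ends} are the two neighbours of $x$ on the hamiltonian cycle, and its \emph{spare vertices} are the other neighbours of $x$. A piece has only one hamiltonian path between two neighbours of $x$, and this path joins the ends.

\begin{lemma}\label{lem:strong}
Let $G$ be a $3$-connected uniquely hamiltonian graph with minimum degree $d$. Then every finite set $M\supseteq M_{deg}(G)$ with minimum $d$ is uhc-realizable. If $|M|>1$, it is strongly uhc-realizable.
\end{lemma}

\begin{proof}
For large $n$ take vertices $y_i,z_i$ with $i\in\mathbb Z_n$ and join $y_i$ to $z_{i-d+2},\dots,z_{i+1}$. This graph is connected, $d$-regular and vertex-transitive. Such graphs have connectivity at least $2(d+1)/3$ \cite[Theorem 3.4.2]{GR}, so it is $3$-connected.

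Let $x$ have degree $d$ in $G$. For $i=1,\dots,d-1$ replace $y_i$ by a copy of the piece $G-x$. Join one end to $z_i$ and the other to $z_{i+1}$, and match the spare vertices to the other neighbours of $y_i$. Each replacement joins two $2$-connected graphs by a matching of size $d\ge3$, and it preserves $3$-connectivity. Indeed, if one vertex is deleted from each side, both sides stay connected and a matching edge survives. If two are deleted from one side, every component of what remains of that side contains a former neighbour of $x$, resp.\ $y_i$, and so is attached to the other side.

Now add arbitrary edges inside $Z=\{z_1,\dots,z_n\}$, and let $C$ be a hamiltonian cycle of the result. Deleting $Z$ leaves $n$ components. Hence exactly two edges of $C$ leave each of them, and $C$ has no edge inside $Z$. The piece replacing $y_i$ is therefore traversed in the unique way between $z_i$ and $z_{i+1}$. This determines both edges of $C$ at $z_2,\dots,z_{d-1}$. For $i=d,\dots,n$ in turn, both edges at $z_2,\dots,z_{i-1}$ are already determined, so $C$ contains the path $z_i,y_i,z_{i+1}$. Thus there is exactly one hamiltonian cycle.

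Turning $\mu-d+1$ vertices of $Z$ into a clique gives them degree $\mu$. Given $D_1,D_2$, we use disjoint cliques: one for each $\mu\in D_1$, and $\lfloor n/(|M|\max M)\rfloor$ for each $\mu\in D_2$. The number of pieces does not depend on $n$, so these graphs have the required properties.
\end{proof}

By \cite[Theorem 3.11]{BDP}, every finite set with minimum $4$ other than $\{4\}$, $\{4,5\}$, $\{4,6\}$ is uhc-realizable. Strong realizability is proved there for sets containing none of $5$, $6$, $7$. Lemma~\ref{lem:strong} removes this restriction:

\begin{theorem}\label{thm:four}
Every finite set with minimum $4$ other than $\{4\}$, $\{4,5\}$ and $\{4,6\}$ is strongly uhc-realizable.
\end{theorem}

\section{Arbitrary minimum degree}

A \emph{strand} is a graph with a \emph{first} vertex $s$ and a \emph{last} vertex $t$ that has exactly one hamiltonian path from $s$ to $t$. A single vertex is a strand with $s=t$. Edges not on the path are \emph{chords}, and we use the same word for edges not on a unique hamiltonian cycle. Deleting chords from a strand gives a strand. So does \emph{concatenating} disjoint strands, that is, joining the last vertex of each to the first vertex of the next.

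A strand will be attached to the rest of a graph by two \emph{end edges}, one at $s$ and one at $t$. \emph{Degrees in a strand always include these two edges.} For example, the vertex of a one-vertex strand has degree $2$.

Our basic operation is the following. Let $F$ be a strand with first vertex $s'$ and last vertex $t\ne s'$. Let $K\subseteq V(F)\setminus\{t\}$ be a nonempty set of vertices that are pairwise joined by chords. Let $m\ge2$, and let $B_1,\dots,B_m,A_1,\dots,A_{m-1}$ be further strands, called \emph{blocks}. With new vertices $s,u_1,\dots,u_m,v_1,\dots,v_m$ form the concatenation
\begin{equation}\label{eq:path}
s,\ u_1,B_1,v_1,A_1,\ u_2,B_2,v_2,A_2,\ \dots,\ u_m,B_m,v_m,\ F
\end{equation}
and add
\begin{itemize}
\item all edges from $s$ to $B_1,\dots,B_m$, all edges from $t$ to $A_1,\dots,A_{m-1}$, and the edge $st$,
\item all edges inside $U=\{u_1,\dots,u_m\}$ and all edges inside $V=\{v_1,\dots,v_m\}$,
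\item all edges from $u_1$ to $K$.
\end{itemize}
We call this \emph{wrapping} $F$. The \emph{hub} of a block $B_j$ is $s$, and the hub of a block $A_j$ is $t$.

The pattern comes from a graph found by computer in \cite{BDP}. If $F$ is an edge, $m=2$, the blocks are single vertices and $st$ is omitted, we get the $\{4,10\}$-seed on ten vertices given there. Joining a hub to a whole block is Fleischner's splicing \cite{F}, in the form of \cite[Corollary 3.2(iv)]{BDP}. The use of $K$ extends \cite[Remark 3.4(ii)]{BDP} from one chord to a clique of chords. The new point is that this clique grows, so the operation can be repeated to raise the degrees in $K$.

\begin{lemma}\label{lem:wrap}
Wrapping $F$ gives a strand from $s$ to $t$ in which the vertices of $K\cup\{u_1\}$ are pairwise joined by chords.
\end{lemma}

\begin{proof}
Let $P$ be a hamiltonian path from $s$ to $t$. We must show that it is the path given by \eqref{eq:path}. It has one edge at $s$ and one at $t$, and does not use $st$. Hence at most three, and so exactly two, edges of $P$ leave each block.

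Put $A_m=F-t$. The edges leaving $A_m$ are $v_ms'$, edges at $t$, and edges at $u_1$, so $P$ contains at most four of them. Suppose it contains four. Then $P$ contains a subpath $k,u_1,k'$ with $k,k'\in K$, and $v_ms'$ is its only edge leaving $V(F)\cup\{u_1\}$. So $P$ ends with a path from $s'$ to $t$ on exactly this set. Replacing $k,u_1,k'$ by the chord $kk'$ gives a second hamiltonian path of $F$ from $s'$ to $t$, a contradiction. Thus exactly two edges of $P$ leave $A_m$. They are not both incident with $u_1$, as this would close a cycle.

Contract each $A_j$ and each $B_j$ to a vertex. Then $P$ becomes a hamiltonian path of the contracted graph. This graph contains the cycle
\[
R=u_1,B_1,v_1,A_1,\dots,u_m,B_m,v_m,A_m,u_1,
\]
which we orient as written. Apart from its two neighbours on $R$, each $B_j$ is adjacent only to $s$, and each $A_j$ only to $t$. There are two cases.

\medskip
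\noindent\textbf{(a)} \emph{$P$ begins with $s,B_i$ for some $i$.} Let it end with $A_j,t$. Then $P$ contains all edges of $R$ except one at $B_i$ and one at $A_j$. Let $p$ and $q$ be the respective other ends of these two edges. All other vertices of $U\cup V$ have both their edges of $P$ on $R$. Hence $p\neq q$ and $pq$ is an edge of $P$, so $p$ and $q$ are both in $U$ or both in $V$.

If they are in $U$, then $p=u_i$ and $q=u_{j+1}$, where $u_{m+1}=u_1$, and $P$ contains the segment of $R$ from $q$ to $p$. If they are in $V$, then $p=v_i$ and $q=v_j$, and $P$ contains the segment of $R$ from $p$ to $q$. Either segment forms a cycle with $pq$, so this case cannot occur.

\medskip
\noindent\textbf{(b)} \emph{$P$ begins with $s,u_1$.} Then $P$ contains both edges of $R$ at every $B_i$. In particular it contains $u_1B_1$ and not $u_1A_m$. So $P$ ends with $v_m,A_m,t$, and contains both edges of $R$ at every other $A_j$. Therefore $P$ visits the blocks and $F$ in the order \eqref{eq:path} and traverses each from its first to its last vertex. As they are strands, $P$ is determined.
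\end{proof}

When we wrap repeatedly, we always replace $K$ by $K\cup\{u_1\}$. The vertices added in the $i$-th wrapping form \emph{level} $i$, and we write $s^i,u^i_j,U^i,V^i$ for the vertices and sets of that level.

\begin{theorem}\label{thm:mindeg}
For every $d\ge2$ there is a uniquely hamiltonian graph with minimum degree at least $d$ and at most $(2d)^{2d}$ vertices.
\end{theorem}

\begin{proof}
We construct strands $F_d$ with minimum degree at least $d$. Let $F_2$ be a single vertex. To get $F_{d+1}$, start with an edge $wt$ and $K=\{w\}$. Wrap it $d-1$ times, with $m=d$ and all blocks copies of $F_d$.

Every vertex of a block gains an edge to its hub. Every other vertex is incident with at least $d-1$ chords: those in $U^i$ and $V^i$ inside these sets, the hubs to their blocks, and $w$ to $u_1^1,\dots,u_1^{d-1}$. So all degrees are at least $d+1$.

The orders $n_d$ of these strands satisfy $n_2=1$ and
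\[
n_{d+1}=(d-1)\bigl((2d-1)n_d+2d+1\bigr)+2\le 4d^2n_d .
\]
Take two copies of $F_d$ and join the last vertex of each to the first vertex of the other. This gives a uniquely hamiltonian graph on $2n_d\le(2d)^{2d}$ vertices if $d\geq 3$. For $d=2$ take a triangle.
\end{proof}

For the orders $n$ of these graphs the minimum degree is at least $(\frac12-o(1))\log n/\log\log n$. So the bound of Bondy and Jackson is sharp up to a factor $O(\log\log n)$.

\medskip

The graphs just constructed have $2$-edge-cuts. To avoid them we need strands that can take the place of a vertex. Let $F$ be a strand and $Z\subseteq V(F)$. Consider all graphs $H$ that contain $F$ as a proper induced subgraph in such a way that the edges leaving $F$ are its two end edges and any number of further edges at $Z$.
\begin{itemize}
\item $Z$ is \emph{safe} if every hamiltonian cycle of every such $H$ contains both end edges and no other edge leaving $F$. The empty set is always safe.
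\item $Z$ is a set of \emph{terminals} if it contains neither the first nor the last vertex of $F$, and every hamiltonian cycle of every such $H$ contains exactly two edges leaving $F$.
\end{itemize}
Let $t$ be the last vertex of $F$. A \emph{guard} in $F$ is a strand $Q$, induced by consecutive inner vertices of the path of $F$, that has a safe set $Z_Q$ such that every chord leaving $Q$ is incident with $t$ or with $Z_Q$.

\begin{lemma}\label{lem:terminals}
Let $W$ be a set of vertices of a strand $F$, each lying on the path directly between two guards. If these $2|W|$ guards are disjoint from each other and from $W$, then $W$ is a set of terminals.
\end{lemma}

\begin{proof}
Let $C$ be a hamiltonian cycle of a graph $H$ as above, with $Z=W$. If $C$ uses no chord between a guard and $t$, then by safety it uses both end edges of that guard.

For each edge of $C$ leaving $F$ at a vertex $z\in W$, the cycle misses one of the two path edges at $z$. So it uses a chord from the corresponding guard to $t$, and different edges give different guards. Since $C$ has only two edges at $t$, at most two of its edges leave $F$ at $W\cup\{t\}$. With the end edge at the first vertex this makes at most three edges, and hence exactly two.
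\end{proof}

\begin{remark}\label{rem:replace}
Let $H$ be a multigraph with at least three vertices and exactly one hamiltonian cycle, which we orient. Replace each vertex $h$ by a strand $F_h$ with at least two vertices and a set of $\deg(h)-2$ terminals. Replace each edge $hh'$ of the cycle by an edge from the last vertex of $F_h$ to the first vertex of $F_{h'}$. Replace each other edge by an edge between terminals of the corresponding strands, using every terminal once. The result is a uniquely hamiltonian graph in which the edges between different strands form a matching.
\end{remark}

Indeed, a hamiltonian cycle of the result has exactly two edges leaving each $F_h$, so it contracts to the hamiltonian cycle of $H$. It therefore traverses each $F_h$ between its first and last vertex.

\medskip

We now adjust the construction of Theorem~\ref{thm:mindeg} to get exact degrees. Fix $d\ge4$ and $\Delta\ge(3d)^{2d}$, and call a vertex \emph{deficient} if its degree is less than $d$.

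Two chords \emph{cross} if their four ends are distinct and alternate along the path. A \emph{linking set} of a strand is a set of chords that covers all vertices and is connected under the crossing relation. Linking sets will give $3$-connectivity. For $1\le j\le d-2$ we call a strand \emph{$j$-good} if
\begin{description}
\item[(i)] all its degrees lie in $\{d-j,\dots,d\}\cup\{\Delta\}$,
\item[(ii)] it has at most $(8d^2)^{d-2-j}$ deficient vertices,
\item[(iii)] it is a single vertex, or it has a linking set and a vertex of degree $d-j$ lying strictly between the ends of a chord of this set.
\end{description}
A single vertex is $(d-2)$-good.

\begin{lemma}\label{lem:exact}
Let $F$ be $j$-good, let $e\ge4$ be even, and let $\tau\in\{0,2,4\}$. Then there is a strand $F^*$ whose vertices are
\begin{itemize}
\item those of $8(e-2)(d-1)$ disjoint copies of $F$, in which the degree of each deficient vertex has grown by one and the other degrees are unchanged,
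\item one vertex of degree $e$ and a set of $\tau$ terminals of degree $d-1$,
\item further vertices of degree $d$ or $\Delta$, at least one of them of degree $d$.
\end{itemize}
Moreover, $F^*$ has a linking set containing a chord that has all these copies of $F$ strictly between its ends.
\end{lemma}

\begin{proof}
Let $g$ be the number of deficient vertices of $F$, so $1\le g\le(8d^2)^{d-3}$. Let $\varepsilon\in\{0,1\}$ have the parity of $\Delta$, and put
\[
r=\Delta-2-\varepsilon-(4d-4)g,\qquad n=2d+r .
\]
Then $r$ is even and $r\ge d^2$.

\medskip
\noindent\emph{Ladders.} We first build a block that brings the degree of its hub up to $\Delta$. Concatenate
\[
L_0,z_1,L_1,z_2,\dots,z_n,L_n ,
\]
where $L_0,\dots,L_{2d}$ are copies of $F$, while the other $r$ strands $L_i$ and all $z_i$ are single vertices. For $i>2d$ join $L_i$ to $z_{i-d+3},\dots,z_{i-1}$, so that it has degree $d-1$.

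The numbers $\lambda_i=d-\deg(z_i)$ lie between $1$ and $d-2$, and their sum $n(d-2)-r(d-3)$ is even. Any $n\ge d^2$ numbers with these two properties are the degrees of a graph. Indeed, by the Erd\H{o}s--Gallai theorem \cite{EG} it suffices that, in non-increasing order,
\[
\sum_{i\le k}\lambda_i\le k(k-1)+\sum_{i>k}\min(\lambda_i,k)\qquad\text{for all }k.
\]
The left side is at most $k(k-1)$ if $k\ge d-1$, and at most $(d-2)^2\le n-k$ otherwise. We add such a graph on $z_1,\dots,z_n$, so that all $z_i$ get degree $d$, and call the result a \emph{ladder}.

We have $\lambda_1=\lambda_3=\lambda_5=\lambda_7=d-2$. In a \emph{special ladder} we decrease the first $\tau$ of these four numbers by one before adding the graph. This preserves both properties and leaves a set $W$ of $\tau$ vertices $z_i$ with degree $d-1$.

Both kinds of ladder are strands. A hamiltonian path from the first to the last vertex must use all edges joining $L_0,\dots,L_{2d}$ to the rest of the ladder. This determines its two edges at $z_1,\dots,z_{2d}$. For $i=2d+1,\dots,n$ in turn, the edges from $L_i$ to $z_{i-d+3},\dots,z_{i-1}$ are then unavailable. So the path contains $z_iL_i$, and also $L_iz_{i+1}$ if $i<n$.

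\medskip
\noindent\emph{The strand $F^*$.} Put $\ell=e-2$ and $m=2d-4$. Start with a single vertex $w$ and $K=\{w\}$. For $i=1,\dots,\ell$, append a new last vertex $t^i$ to the current strand and then wrap it. On each level, $B_1$ and $A_1$ are ladders, $A_2$ is the concatenation of two copies of $F$, and every other block is a copy of $F$. On level $\ell$ the ladder $A_1$ is special. The blocks of each hub $s^i$ or $t^i$ then contain $4d-4$ copies of $F$ in total.

By Lemma~\ref{lem:wrap} this gives a strand. Of the chords added by the wrappings we keep only the following:
\begin{enumerate}
\item the chords from each hub to the deficient vertices of its blocks, except those to $W$;
\item the chords $s^it^i$, if $\varepsilon=1$;
\item the chords $\gamma_i=u_1^iw$, and a perfect matching on $u_1^1,\dots,u_1^\ell$ (recall that $\ell$ is even);
\item a graph $K_{d-2,d-2}$ on each $V^i$;
\item on each $U^i$, a graph obtained from $K_{d-2,d-2}$ by replacing two edges $u_1^ip$ and $u_1^iq$ by $pq$.
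\end{enumerate}
Call the result $F^*$. Each hub has degree $2+\varepsilon+(4d-4)g+r=\Delta$, and $w$ has degree $2+\ell=e$. Each $u_1^i$ has degree $2+2+(d-4)=d$. The other vertices of $U^i\cup V^i$ have degree $d$, and so do the ladder vertices outside $W$ and the copies of $F$. The copies $L_0,\dots,L_7$ in the special ladder are guards with empty safe sets, since their hub $t^\ell$ is the last vertex of $F^*$. So $W$ is a set of terminals by Lemma~\ref{lem:terminals}.

\medskip
\noindent\emph{The linking set.} Take the chords $\gamma_i$, the chords in items 1, 4 and 5, the chords between vertices $z_i$ of the ladders, and, unless $F$ is a single vertex, the linking sets from (iii) in the copies of $F$. These chords cover all vertices.

The blocks of level $i$ lie between $u_1^i$ and $w$, while $s^i$ precedes $u_1^i$ and $t^i$ comes after $w$. Hence each chord of level $i$ in item 1 crosses $\gamma_i$, and those at $t^i$ also cross $\gamma_\ell$. A chord inside $U^i$, inside $V^i$, or between two vertices $z_a,z_b$ of a ladder has a copy of $F$ or a single vertex $L_c$ between its ends. It therefore crosses a chord in item 1. By (iii), so does some chord of the linking set of each copy of $F$. Thus the chosen chords form a linking set. All copies of $F$ lie between the ends of $\gamma_\ell$.
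\end{proof}

This gives our main result.

\begin{theorem}\label{thm:main}
Let $M$ be a finite set of integers with minimum $d\ge4$ and maximum at least $(3d)^{2d}$. If $M$ contains an even number, then it is strongly uhc-realizable. Otherwise it is not uhc-realizable.

In particular, for each $d\ge 4$ all but finitely many of the finite sets that have minimum $d$ and contain an even number are strongly uhc-realizable.
\end{theorem}

\begin{proof}
Sets without an even number are excluded by Thomason's theorem \cite{Thomason}. So let $M$ contain an even number, and put $\Delta=\max M$.

Let $F$ be $j$-good with $j\ge2$ and with $g$ deficient vertices. Apply Lemma~\ref{lem:exact} with $e=2\lfloor d/2\rfloor\in\{d-1,d\}$ and $\tau=0$. The result has at most $8(d-2)(d-1)g+1\le8d^2g$ deficient vertices and is $(j-1)$-good. Starting from a single vertex, we thus reach a $1$-good strand.

Apply the lemma to this strand with an even $e\in M$, once with $\tau=2$ and once with $\tau=4$. We get two strands with linking sets in which the $\tau$ terminals have degree $d-1$ and all other degrees lie in $\{d,e,\Delta\}$.

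There is a $3$-connected uniquely hamiltonian graph with degree set $\{3,4\}$ \cite[Lemma 3.6]{BDP}. Doubling its chords gives a $3$-edge-connected multigraph $H$ with degrees $4$ and $6$ and exactly one hamiltonian cycle. Replace its vertices by copies of our two strands as in Remark~\ref{rem:replace}. The resulting graph $G$ is uniquely hamiltonian, has minimum degree $d$, and satisfies $M_{deg}(G)\subseteq M$. By Lemma~\ref{lem:strong} it remains to show that $G$ is $3$-connected.

As $G$ is hamiltonian, it is $2$-connected. Suppose that $\{p,q\}$ is a cut. It splits the hamiltonian cycle into two paths $I_1,I_2$ from $p$ to $q$ whose interiors are nonempty and not joined by an edge. Every chord has both ends in $I_1$ or both in $I_2$, and a chord of the first kind never crosses one of the second kind. Because of its linking set, each of the substituted strands is therefore contained in $I_1$ or in $I_2$, and both possibilities occur. Every edge between a strand in $I_1$ and a strand in $I_2$ is incident with $p$ or $q$. These edges form a matching, so there are at most two of them. This contradicts the $3$-edge-connectivity of $H$.
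\end{proof}

The bound on the maximum cannot be replaced by a subexponential function of $d$. This follows from Thomassen's argument in \cite{Thomassen}, which we repeat for comparison.

\begin{remark}\label{rem:lower}
A uniquely hamiltonian graph with minimum degree $d\ge4$ has maximum degree $\Delta>(4/3)^{h}/(6d)$, where $h=\lfloor d/2\rfloor-1$.
\end{remark}

\begin{proof}
A graph with a hamiltonian cycle $C$ has a second one if some vertex set $S$ is independent in $C$ and every vertex outside $S$ is joined to $S$ by an edge not on $C$ \cite{Thomassen}. Orient $C$ and toss a fair coin for each vertex. Let $S$ consist of the vertices that show heads while their successor shows tails. Then $S$ is independent in $C$.

For each vertex $x$ fix $h$ vertices joined to $x$ by chords, no two consecutive on $C$. The event that none of them is in $S$ has probability $(3/4)^h$. It involves at most $d$ coins, and each coin is involved in at most $2\Delta$ such events. If $6d\Delta(3/4)^h\le1$, the Lov\'asz Local Lemma gives an outcome in which none of the events occurs.
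\end{proof}

\section{Arbitrary connectivity}

A block is separated from the rest of the graph by its hub and its two neighbours on the path. To remove these cuts we use blocks with large safe sets and join these sets to each other.

Let $G-x$ be a piece of a uniquely hamiltonian graph, regarded as a strand between its ends. Concatenate
\[
P_0,z_1,P_1,\dots,z_N,P_N,
\]
where the $P_i$ are copies of the piece and the $z_i$ are single vertices. Make $Z=\{z_1,\dots,z_N\}$ a clique and join every spare vertex to all of $Z$. Call the result $Q_N$.

\begin{lemma}\label{lem:safe}
$Q_N$ is a strand and $Z$ is safe.
\end{lemma}

\begin{proof}
Let $H$ contain $Q_N$ as in the definition of safe sets, and let $C$ be a hamiltonian cycle of $H$. At least $2(N+1)$ edges of $C$ leave the pieces. Each of them is one of the two end edges of $Q_N$ or one of the at most $2N$ edges of $C$ at $Z$. So equality holds. This means that $C$ uses both end edges, that all its edges at $Z$ go to pieces, and that exactly two of its edges leave each piece.

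Each piece is thus traversed by a hamiltonian path between two neighbours of $x$, which must be the unique path between its ends. So the part of $C$ in $Q_N$ is determined. Taking for $H$ the graph $Q_N$ with one new vertex joined to its first and last vertex shows that $Q_N$ is a strand.
\end{proof}

\begin{lemma}\label{lem:conn}
Let $k\ge2$. If there is a $k$-connected uniquely hamiltonian graph $G$, then there are $(k+1)$-connected strands with arbitrarily large sets of terminals.
\end{lemma}

\begin{proof}
Let $N\ge k+2$ and build $Q_N$ from a piece $G-x$. Start with an edge $wt$ and $K=\{w\}$, and wrap it $N$ times with $m=N$. Each $B_j$ is a copy of $Q_N$. Each $A_j$ is the concatenation of a copy of $Q_N$, a single \emph{middle vertex}, and another copy of $Q_N$. The blocks $A_j$ of all levels have the same hub $t$.

We add further edges. Directly after the $i$-th wrapping, we turn the union $Z^i$ of the sets $Z$ in the blocks $B_j$ of level $i$ into a clique. After the last wrapping, we do the same with the union $Z^0$ of the sets $Z$ in the blocks $A_j$ of all levels, and with the set $W$ of all middle vertices. Call the result $F$.

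\medskip
\noindent\emph{The added edges preserve being a strand.} We may apply Lemma~\ref{lem:safe} to a hamiltonian path by closing it with a new vertex. After the $i$-th wrapping, a hamiltonian path from $s^i$ to $t$ has only one edge at $s^i$. So it leaves all but at most one of the blocks $B_j$ of level $i$ by their end edges only. Each new edge in $Z^i$ joins two different blocks, and hence is not used.

In the last step we argue in the same way with $t$. All but at most one of the copies of $Q_N$ in the blocks $A_j$ are left by both their end edges and by no other edge. So no new edge in $Z^0$ is used. Also, at most one middle vertex misses one of its two path edges, so no edge inside $W$ is used.

The copies of $Q_N$ in the blocks $A_j$ are guards in $F$. By Lemma~\ref{lem:terminals}, the $N(N-1)$ vertices of $W$ form a set of terminals.

\medskip
\noindent\emph{$F$ is $(k+1)$-connected.} Let $X$ be a set of at most $k$ vertices. Consider the pairs of cliques
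\[
(U^i,Z^i),\quad (Z^i,V^i),\quad (V^i,Z^0)\quad(1\le i\le N),\qquad (W,Z^0),\qquad (K,Z^0).
\]
Each pair is joined by at least $N-1>k$ disjoint subpaths of the hamiltonian path. For $(K,Z^0)$ take on each level the path from $u_1^i$ to the next vertex of $Z^0$. For the other pairs take paths through a single piece. So the vertices of all these cliques that are not in $X$ lie in one component $Y$ of $F-X$. Every hub is adjacent to a whole clique $Z^i$ with $i\geq 0$, so the hubs not in $X$ lie in $Y$ too.

It remains to consider a vertex $y\notin X$ in a piece. If the hub of its block is not in $X$, then $y\in Y$. Otherwise $X$ contains at most $k-1$ other vertices. By Menger's theorem in $G$, the piece contains $k$ paths from $y$ to distinct neighbours of $x$ that share only $y$. One of them may be trivial. Extend each path by one edge: from an end of the piece along its end edge, and from a spare vertex to the set $Z$ of its copy of $Q_N$. As $N\ge k+2$, the $k$ new end vertices can be chosen distinct. All of them lie in the cliques above. One of the $k$ paths avoids $X$, so $y\in Y$.
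\end{proof}

\begin{theorem}\label{thm:conn}
For every $k$ there is a $k$-connected uniquely hamiltonian graph.
\end{theorem}

\begin{proof}
For $k\le2$ take a triangle. Assume that the statement holds for some $k\ge2$. By Lemma~\ref{lem:conn} there is a $(k+1)$-connected strand. Take two copies of it, one from $s$ to $t$ and one from $s'$ to $t'$. Add the edges $ts'$ and $t's$, and $k+1$ parallel edges between $s$ and $s'$. The resulting multigraph $H$ is $(k+1)$-edge-connected.

A hamiltonian cycle of $H$ uses at most one of the parallel edges, and hence exactly two edges between the copies. These two edges have no common end, as each copy has more than one vertex. So they are $ts'$ and $t's$, and $H$ has exactly one hamiltonian cycle.

Replace the vertices of $H$ by $(k+1)$-connected strands from Lemma~\ref{lem:conn} as in Remark~\ref{rem:replace}. This is possible because every subset of a set of terminals is a set of terminals. The result is a uniquely hamiltonian graph. Deleting at most $k$ vertices leaves each strand connected. It destroys at most $k$ edges between strands, since these form a matching. As $H$ is $(k+1)$-edge-connected, the graph remains connected.
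\end{proof}

\section{Final remarks}

For each minimum $d\ge4$, finitely many sets are not covered by our results. For $d=4$ they are still $\{4\}$, $\{4,5\}$ and $\{4,6\}$, the first being the subject of Sheehan's conjecture. By Lemma~\ref{lem:strong}, each of the other two is strongly uhc-realizable as soon as it is uhc-realizable.

Two quantitative gaps also remain. The best bound on the maximum in Theorem~\ref{thm:main} lies between $2^{\Omega(d)}$ and $2^{O(d\log d)}$, by Remark~\ref{rem:lower}. The same is true of the smallest order of a uniquely hamiltonian graph with minimum degree at least $d$, by \cite{BJ} and Theorem~\ref{thm:mindeg}. We have not tried to make the graphs small. The strands $F_3$, $F_4$ and $F_5$ have $10$, $116$ and $2465$ vertices, so our example for minimum degree $5$ has $4930$ vertices.

\begin{thebibliography}{99}

\bibitem{AJ} S.~Abbasi and A.~Jamshed. A degree constraint for uniquely Hamiltonian graphs. \emph{Graphs Combin.} 22 (2006), 433--442.

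\bibitem{BJ} J.~A. Bondy and B.~Jackson. Vertices of small degree in uniquely Hamiltonian graphs. \emph{J. Combin. Theory Ser. B} 74 (1998), 265--275.

\bibitem{BDP} G.~Brinkmann and M.~De Pauw. Uniquely hamiltonian graphs for many sets of degrees. \emph{Discrete Math. Theor. Comput. Sci.} 26:3 (2024), \#7. arXiv:2304.08946.

\bibitem{ES} R.~C. Entringer and H.~Swart. Spanning cycles of nearly cubic graphs. \emph{J. Combin. Theory Ser. B} 29 (1980), 303--309.

\bibitem{EG} P.~Erd\H{o}s and T.~Gallai. Graphs with prescribed degrees of vertices (in Hungarian). \emph{Mat. Lapok} 11 (1960), 264--274.

\bibitem{F} H.~Fleischner. Uniquely Hamiltonian graphs of minimum degree 4. \emph{J. Graph Theory} 75 (2014), 167--177.

\bibitem{GKN} A.~Gir\~ao, T.~Kittipassorn and B.~Narayanan. Long cycles in Hamiltonian graphs. \emph{Israel J. Math.} 229 (2019), 269--285. arXiv:1709.04895.

\bibitem{GR} C.~Godsil and G.~Royle. \emph{Algebraic Graph Theory}. Springer, 2001.

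\bibitem{HSV} P.~Haxell, B.~Seamone and J.~Verstra\"ete. Independent dominating sets and hamiltonian cycles. \emph{J. Graph Theory} 54 (2007), 233--244.

\bibitem{LLN} H.~Liu, X.~Liu and B.~Ning. Every $r$-regular Hamiltonian graph with $r\ge17$ contains a second Hamilton cycle. arXiv:2611.06985, 2026.

\bibitem{Sheehan} J.~Sheehan. The multiplicity of Hamiltonian circuits in a graph. In \emph{Recent Advances in Graph Theory}, Academia, Prague, 1975, 477--480.

\bibitem{Thomason} A.~G. Thomason. Hamiltonian cycles and uniquely edge colourable graphs. \emph{Ann. Discrete Math.} 3 (1978), 259--268.

\bibitem{Thomassen} C.~Thomassen. Independent dominating sets and a second Hamiltonian cycle in regular graphs. \emph{J. Combin. Theory Ser. B} 72 (1998), 104--109.

\bibitem{Tutte} W.~T. Tutte. On Hamiltonian circuits. \emph{J. London Math. Soc.} 21 (1946), 98--101.

\end{thebibliography}

\end{document}
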